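\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\title{Short Kloosterman sums with several poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n^*$ be the inverse of $n$ modulo $m$. We prove that the function
$e^{2\pi i an^*/m}$ is Gowers uniform of every order on almost all
subintervals of length $(\log m)^A$ of any longer initial interval. We deduce
cancellation in very short Kloosterman sums with any number of poles, for almost
all spacings of the poles. We also obtain a constant saving for fixed poles, and
cancellation in very short sums over primes for almost all shifts.
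\end{abstract}

\section{Introduction}

Below $m$ is a large integer, $n^*$ is the inverse of $n$ modulo $m$, and
$e_m(z)=e^{2\pi iz/m}$. For an integer $a$ we put
$$
f_a(n)=e_m(an^*)\quad\text{if }(n,m)=1,\qquad f_a(n)=0\quad\text{otherwise}.
$$
The symbol $\E$ denotes an arithmetic mean, and the letters $p,q,r$ denote primes.

One expects $f_a$ to behave randomly on very short intervals. For prime $m$, the
Weil bound confirms this on intervals somewhat longer than $m^{1/2}$. On much
shorter intervals, the method of Karatsuba, Korolev, Bourgain and Garaev
estimates the mean of $f_a$ over $[1,N]$. It rests on the identity
$(xy)^*=x^*y^*$, which is of no direct use once a second pole is present. In this
paper we study the joint behaviour of several values of $f_a$ in this short range.

\section{Statement of our results}

Our basic result concerns the Gowers norms. For a finite interval $I$ of
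integers let
$$
\|g\|_{U^k(I)}^{2^k}=\E\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}g(n+\omega\cdot\mathbf h).
$$
Here $\mathcal C$ is complex conjugation, and the mean is over all
$(n,\mathbf h)\in\Z\times\Z^k$ for which the $2^k$ arguments lie in $I$.

\begin{theorem}\label{T1}
Let $k\ge2$ and $\eps>0$. There is $A$ such that for all sufficiently large $m$,
all $a$ coprime to $m$, all integers $N\ge H\ge(\log m)^A$ and every
multiplicative function $\alpha$ with $|\alpha|\le1$,
$$
\sum_{0\le x<N}\|\alpha f_a\|_{U^k(x,x+H]}\le\eps N .
$$
\end{theorem}

For prime $m$, the Gowers norms of $f_a$ over the whole of $\Z_m$ were bounded by
Fouvry, Kowalski and Michel~\cite{FKM}. Browning and Haynes~\cite{BH} estimated
short Kloosterman sums in mean square over their position, by extending the
average to all residues. In Theorem~\ref{T1} the whole range of averaging may be
as short as a power of $\log m$. The theorem is modelled on the local uniformity
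of multiplicative functions studied in~\cite{MRTTZ}.

From it we derive a bound for sums with several poles.

\begin{theorem}\label{T2}
Let $t_1,\ldots,t_k$ be distinct nonzero integers and let $\eps>0$. There is $A$
such that for all sufficiently large $m$, all $a$ coprime to $m$, all integers
$N,H\ge(\log m)^A$ and any functions $g_i$ on $\Z$ with $|g_i|\le1$,
$$
\sum_{h\le H}\Bigl|\sum_{n\le N}f_a(n)g_1(n+t_1h)\cdots g_k(n+t_kh)\Bigr|\le\eps HN .
$$
\end{theorem}

Take $g_i=f_{a_i}$ with arbitrary $a_i$, and suppose that $\log N/\log\log m$ and
$\log H/\log\log m$ tend to infinity. Then for all but $o(H)$ of the spacings $h\le H$,
$$
\sum_{n\le N}e_m\bigl(an^*+a_1(n+h)^*+\ldots+a_k(n+kh)^*\bigr)=o(N),
$$
where undefined terms are omitted. For prime $m$ we know of no earlier estimate
of this kind with $N,H<m^{1/2-\eps}$; see~\cite{FKMRRS} for lengths near $m^{1/2}$.

The choice $g_i=1$ gives the one-pole bound
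\begin{equation}\label{one}
\Bigl|\sum_{n\le N}f_a(n)\Bigr|\le\eps N\qquad\text{for }N\ge(\log m)^{A(\eps)}.
\end{equation}
Following Karatsuba~\cite{Kar}, such sums were estimated by Korolev~\cite{Kor},
who also allowed a linear term, and by Bourgain and Garaev~\cite{BG1,BG2}. Their
bounds give explicit savings, but require $\log N>(\log m)^{2/3}$.

The exponent $A$ has to grow as $\eps\to0$. Indeed, let $m$ be prime and
$N=\lceil(\log m)^A\rceil$, and let $W$ be the product of the primes up to
$\frac15\log m$. By formula~\eqref{rec} below, the mean of
$\sum_{n\le N}f_{Wb}(n)$ over $b\le m^{1/4}$ equals
$\#\{n\le N:n\mid W\}+o(1)$, and this is $\gg_AN$.

For fixed poles we obtain a constant saving.

\begin{theorem}\label{T3}
Let $F(X)=\sum_{i=0}^kc_i/(X+i)$, where the $c_i$ are integers with nonzero sum.
There are $\kappa,A>0$ such that for all sufficiently large primes $m$ and all
integers $N\ge(\log m)^A$,
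$$
\max_{(a,m)=1}\Bigl|\sum_{n\le N}e_m(aF(n))\Bigr|\le(1-\kappa)N .
$$
\end{theorem}

Our last application is to sums over primes. For prime $m$, Bourgain~\cite{B}
estimated $\sum_{p\le N}f_a(p)$ when $N>m^{1/2+\eps}$. A very short average over
shifts removes this restriction.

\begin{theorem}\label{T4}
For every $\eps>0$ there is $A$ such that for all sufficiently large $m$, all $a$
coprime to $m$ and all integers $(\log m)^A\le H\le N\le m$,
$$
\sum_{h\le H}\Bigl|\sum_{p\le N}f_a(p+h)\Bigr|\le\eps H\pi(N).
$$
\end{theorem}

These results fall short of Hooley's conjecture~\cite{Ho2}, which predicts
square-root cancellation in every interval. We obtain no power saving, and we do
not treat an individual interval in general position. We also do not know
whether the sum in Theorem~\ref{T3} is $o(N)$.

\section{Lemmas}

Let $K$ be a large constant, and let $m$ be large in terms of $K$. Put
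$$
L=\log m,\qquad\lambda=\log L,\qquad\mu=\log\lambda .
$$
We write $\cP(X)$ for the set of primes in $(X,2X]$. A triple $(P,Q,R)$ of powers
of two is called \emph{admissible} if
$$
L^K\le P\le L^{K^2},\qquad\lambda^K\le Q\le\lambda^{K^2},\qquad\mu^K\le R\le\mu^{K^2}.
$$
Its \emph{box} is the set of products $pqr$ with $p\in\cP(P)$, $q\in\cP(Q)$,
$r\in\cP(R)$. We also put $t=\lceil\lambda\rceil$ and $S=\lceil K\lambda/\mu\rceil$.

We first count equal sums of reciprocals, for a set of denominators with small
least common multiple. The step from a congruence to an equation is
Karatsuba's~\cite{Kar}.

\begin{lemma}\label{L1}
Let $(P,Q,R)$ be admissible, and let $\cQ\subset\cP(Q)$ with $S\le|\cQ|\le2S$.
Choose $q_i\in\cQ$ and $r_i\in\cP(R)$, $1\le i\le2t$, uniformly and
independently. Then
\begin{equation}\label{rel}
\sum_{i\le t}\frac1{q_ir_i}=\sum_{i>t}\frac1{q_ir_i}
\end{equation}
holds with probability at most $(28/\sqrt K)^t$.
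\end{lemma}

\begin{proof}
Put $j_0=\lfloor\mu/\log R\rfloor$, so that $j_0\ge\mu/(2\log R)$. Let
$1\le j\le j_0$ and $q\in\cQ$. The difference of two sums $1/r_1+\ldots+1/r_j$
has numerator at most $j(2R)^{2j}\le R^{3j}\le\lambda^3<q$ in absolute value. So
two such sums that are congruent modulo $q$ are equal. Since $j<R$, they then
involve the same primes with the same multiplicities. Hence the sum falls in a
given class modulo $q$ with probability at most
\begin{equation}\label{conc}
(j/|\cP(R)|)^j\le R^{-j/2}.
\end{equation}

Fix the $q_i$, and let $j(q)$ be the number of indices with $q_i=q$. Multiplying
\eqref{rel} by $q$, we find
$$
\sum_{i:\,q_i=q}\pm\frac1{r_i}\equiv0\pmod q .
$$
For different $q$ these events are independent. Call $q$ light if
$1\le j(q)\le\mu/\sqrt K$, and heavy if $j(q)>\mu/\sqrt K$. For a light $q$ we
apply \eqref{conc} to $\min(\lceil j(q)/2\rceil,j_0)$ terms of equal sign, fixing
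the others. The congruence therefore has probability at most
$$
\max\bigl(R^{-j(q)/4},e^{-\mu/4}\bigr)\le e^{-j(q)\sqrt K/4}\le(4/\sqrt K)^{j(q)} .
$$
Thus, if at least $t$ indices belong to light primes, \eqref{rel} has
probability at most $(4/\sqrt K)^t$.

Otherwise at least $t$ indices belong to heavy primes. The number of heavy primes
is at most $2t\sqrt K/\mu\le3|\cQ|/\sqrt K$. There are at most $2^{2S}\le2^t$
subsets of $\cQ$ and at most $4^t$ sets of indices. So this case occurs with
probability at most $8^t(3/\sqrt K)^t$. Adding the two bounds proves the lemma.
\end{proof}

The next lemma is the main step. It says that the mean of $f_b$ over a box is
small for most $b$, with respect to any distribution without large atoms. We use
the idea of Gallagher's larger sieve~\cite{Ga}. The resulting control of
collisions is turned into cancellation by averaging over dilations, in the
spirit of Hooley's work on roots of congruences~\cite{Ho1}.

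\begin{lemma}\label{L2}
Let $0<\eta<1$ and $K\ge K_0(\eta)$. Let $w\ge0$ be a function on
$\{0,\ldots,m-1\}$ with $\sum_bw(b)\le1$ and $\max_bw(b)\le L^{-K^4}$. Then for
every admissible triple $(P,Q,R)$,
$$
\sum_bw(b)\Bigl|\E_{p\in\cP(P)}\ \E_{q\in\cP(Q)}\ \E_{r\in\cP(R)}f_b(pqr)\Bigr|\le\eta .
$$
\end{lemma}

\begin{proof}
Split $\cP(Q)$ into sets of cardinality between $S$ and $2S$. It suffices to
prove the bound with $q$ restricted to one such set $\cQ$. Let $u$ be the product
of the primes in $\cQ\cup\cP(R)$. Then
$$
\log u\le2S\log2Q+R\log2R\le3K^3\lambda,\qquad\text{so}\quad u\le L^{3K^3}.
$$

For $0\le b<m$ and $(d,m)=1$, reciprocity gives
\begin{equation}\label{rec}
e_m(bd^*)=e_d(-b\overline m)+O\bigl(b/(md)\bigr).
\end{equation}
Here and below a bar denotes the inverse with respect to the modulus of the
exponential. For $d=pqr$ the main term equals
$e_{qr}(-b\,\overline{mp})\,e_p(-b\,\overline{mqr})$, and the first factor depends
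on $b$ only modulo $u$. Therefore, for $b\equiv v\pmod u$,
$$
\E_{q,r}f_b(pqr)=G_{v,p}(b)+O(1/P),\qquad
G_{v,p}(c)=\E_{q,r}\gamma(v,p,q,r)\,e_p(-c\,\overline{mqr}),
$$
where $|\gamma|\le1$. If $p\mid m$ we take $G_{v,p}=0$. Let $E_{v,p}$ be the set of
$c\in\Z_p$ with $|G_{v,p}(c)|>\eta/2$.

Let $\theta_p$ be the probability that \eqref{rel} holds modulo $p$. By
orthogonality, the mean of $|G_{v,p}|^{2t}$ over $\Z_p$ is at most $\theta_p$. Hence
$$
|E_{v,p}|\le2P(2/\eta)^{2t}\theta_p\qquad\text{for every }v.
$$
If \eqref{rel} fails, then $u$ times the difference of its two sides is a nonzero
integer of absolute value at most $tu\le L^{4K^3}$. This integer has at most
$4K^2$ prime factors exceeding $P$. By Lemma~\ref{L1},
$$
\E_p\theta_p\le(28/\sqrt K)^t+L^{-K/2}.
$$
Since $\lambda\le t\le2\lambda$, for $K\ge K_0(\eta)$ we obtain
\begin{equation}\label{small}
\E_p\max_v|E_{v,p}|\le PL^{-2}.
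\end{equation}

Let $w_v$ be the total weight of the class $v\bmod u$, and let $w_{v,p}(c)$ be the
weight of those $b$ in this class with $b\equiv c\pmod p$. We discard the $v$
with $w_v=0$. For $b\ne b'$, the number $b-b'$ has at most $L/\log P$ prime
factors exceeding $P$. So the proportion of $p\in\cP(P)$ dividing it is $O(L/P)$.
Separating the terms $b=b'$, we get
$$
\E_p\sum_cw_{v,p}(c)^2\ll w_vL^{-K^4}+w_v^2L/P .
$$
By the Cauchy--Schwarz inequality and \eqref{small},
\begin{align*}
\Bigl(\E_p\sum_v\sum_{c\in E_{v,p}}w_{v,p}(c)\Bigr)^2
&\le\Bigl(\E_p\sum_vw_v|E_{v,p}|\Bigr)\Bigl(\sum_v\frac1{w_v}\E_p\sum_cw_{v,p}(c)^2\Bigr)\\
&\ll PL^{-2}\bigl(uL^{-K^4}+L/P\bigr)\ll L^{-1}.
\end{align*}
As $|G_{v,p}|\le1$, the sum in the lemma is at most $\eta/2+O(L^{-1/2})$.
\end{proof}

Let $\cD$ be the union of the boxes of all admissible triples, and put
$\sigma=\sum_{d\in\cD}1/d$. Every $d\in\cD$ satisfies $d\le L^{2K^2}$. To pass to
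multiples of these numbers we use a variance estimate of Tur\'an--Kubilius type,
as in K\'atai~\cite{Kat}.

\begin{lemma}\label{L3}
Let $I$ be an interval of $H\ge L^{5K^2}$ integers, and let $|G|\le1$. Then
$$
\sum_{n\in I}G(n)=\frac1\sigma\sum_{d\in\cD}\ \sum_{y:\,dy\in I}G(dy)+O\Bigl(\frac H{\sqrt{\log K}}\Bigr),
$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
We have $\sigma=\sigma_1\sigma_2\sigma_3$, where the $\sigma_i$ are the sums of the
reciprocals of the primes in the three ranges. By Mertens' theorem,
$\sigma_i=\log K+o(1)$. Put $\nu(n)=\sigma^{-1}\#\{d\in\cD:d\mid n\}$. Then
$$
\sum_{n\in I}\nu(n)=H+O(|\cD|),\qquad
\sum_{n\in I}\nu(n)^2\le H\prod_{i=1}^3\Bigl(1+\frac1{\sigma_i}\Bigr)+O(|\cD|^2).
$$
Hence $\sum_{n\in I}(\nu(n)-1)^2\ll H/\log K$, and the Cauchy--Schwarz inequality
gives the result.
\end{proof}

Finally we need the inverse theorem of Green, Tao and
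Ziegler~\cite[Theorem~1.3]{GTZ}, together with its
converse~\cite[Proposition~8.2]{GT}, in the following form.

\begin{lemma}\label{L4}
Given $k\ge2$ and $\eps>0$, there are $\delta,\delta'>0$ and a family $\Phi$ of
sequences on $\Z$, bounded by $1$, with the following properties. The family is
closed under the substitutions $n\mapsto dn+j$. For every interval $I$ and every
$g$ with $|g|\le1$:

{\rm(i)} if $\|g\|_{U^k(I)}\ge\eps/2$, then
$|\E_{n\in I}g(n)\overline{\phi(n)}|\ge\delta$ for some $\phi\in\Phi$;

{\rm(ii)} if $|\E_{n\in I}g(n)\overline{\phi(n)}|\ge\delta/8$ for some
$\phi\in\Phi$, then $\|g\|_{U^k(I)}\ge\delta'$.
\end{lemma}

Here $\Phi$ consists of the nilsequences $\Psi(\gamma^nz)$ on the finitely many
$(k-1)$-step nilmanifolds given by the inverse theorem, with a fixed bound on the
Lipschitz constant of $\Psi$. The closure property holds because $\gamma$ and $z$
are unrestricted.

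\section{Proof of Theorem~\ref{T1}}

Take $\delta,\delta',\Phi$ from Lemma~\ref{L4}. Put $s=2^k$,
$\rho=\eps\delta(\delta')^s/8$ and $\eta=\rho/64$. We choose in turn a large
integer $T$, a large $K\ge K_0(\eta)$, and $A=2K^4$. All of these depend only on
$k$ and $\eps$.

Suppose that the conclusion fails for $g=\alpha f_a$. Then
$\|g\|_{U^k(x,x+H]}\ge\eps/2$ for at least $\eps N/2$ values of $x\in[0,N)$. Fix
such an $x$. By Lemma~\ref{L4}(i) and Lemma~\ref{L3}, there is $\phi\in\Phi$ with
$$
\frac1\sigma\sum_{d\in\cD}\Bigl|\sum_{y\in J(x,d)}g(dy)\overline{\phi(dy)}\Bigr|\ge\frac34\delta H,
\qquad J(x,d)=\{y:x<dy\le x+H\}.
$$
Put $g_d(y)=\alpha(y)f_a(dy)$. We have $g(dy)=\alpha(d)g_d(y)$ whenever
$(y,d)=1$, and hence for all but $o(H/d)$ of the $y\in J(x,d)$. Averaging over $T$
shifts of the inner sum changes it by $O(T)$. Thus
$$
\frac1\sigma\sum_{d\in\cD}\ \sum_{y\in J(x,d)}
\Bigl|\E_{y<n\le y+T}g_d(n)\overline{\phi(dn)}\Bigr|\ge\frac12\delta H .
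$$
Write $\Lambda(d,y)=\|g_d\|_{U^k(y,y+T]}^s$. By Lemma~\ref{L4}(ii), each summand is
at most $\delta/8+\Lambda(d,y)/(\delta')^s$. Since $|J(x,d)|\le2H/d$, it follows that
$$
\frac1\sigma\sum_{d\in\cD}\ \sum_{y\in J(x,d)}\Lambda(d,y)\ge\frac14\delta(\delta')^sH .
$$
We sum this over $x$. A given pair $(d,y)$ occurs for at most $H$ values of $x$,
and only if $dy\le2N$. Therefore
\begin{equation}\label{low}
\frac1\sigma\sum_{d\in\cD}\ \sum_{y\le2N/d}\Lambda(d,y)\ge\rho N .
\end{equation}

We now bound the left side from above. Let $\mathcal B$ be the box of an
admissible triple $(P,Q,R)$, and put $Y=\lfloor2N/(PQR)\rfloor$. We claim that
\begin{equation}\label{up}
\E_{y\le Y}\ \E_{d\in\mathcal B}\Lambda(d,y)\le\eta+O_k(1/T).
\end{equation}
We expand $\Lambda(d,y)$ as a mean over the pairs $(n,\mathbf h)$ with all
$n+\omega\cdot\mathbf h$ in $[1,T]$. The pairs with some $h_i=0$ contribute
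$O_k(1/T)$. Fix any other pair and write
$$
\sum_{\omega\in\{0,1\}^k}\frac{(-1)^{|\omega|}}{X+n+\omega\cdot\mathbf h}=\frac{U(X)}{V(X)},
\qquad V(X)=\prod_\omega(X+n+\omega\cdot\mathbf h).
$$
Then $V$ is monic of degree $s$, while $U$ has smaller degree and integer
coefficients of size $O_{k,T}(1)$. Moreover $U\ne0$, because the largest value of
$\omega\cdot\mathbf h$ is attained only once. The term of $\Lambda(d,y)$
corresponding to $(n,\mathbf h)$ vanishes unless $(V(y),m)=1$. In that case it equals
$$
\beta(y)f_{b(y)}(d),\qquad b(y)\equiv aU(y)V(y)^*\pmod m,
$$
where $|\beta(y)|\le1$ and $\beta(y)$ does not depend on $d$.

Put $Z=\lceil L^{K^4+1}\rceil$, so that $Z\le Y$. On any $Z$ consecutive integers,
$b(y)$ takes each value at most $s$ times. Indeed, suppose that
$U(y_i)\equiv cV(y_i)\pmod m$ at $s+1$ such points, and let
$\Delta=\prod_{i<j}(y_j-y_i)$. By Cramer's rule, $m$ divides every coefficient of
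$\Delta(U-cV)$. The leading coefficient gives $m\mid\Delta c$, so $m$ divides every
coefficient of $\Delta U$. This is impossible, since $\Delta U\ne0$ and its
coefficients are $O_{k,T}(Z^{s^2})$.

Consequently the weight
$$
w(b)=\frac1Y\#\{y\le Y:(V(y),m)=1,\ b(y)\equiv b\pmod m\}
$$
satisfies $w(b)\le2s/Z\le L^{-K^4}$. Lemma~\ref{L2} now gives \eqref{up}.

Since $\Lambda\ge0$ and $|\mathcal B|Y\le16N\sum_{d\in\mathcal B}1/d$, summing
\eqref{up} over the boxes shows that the left side of \eqref{low} is at most
$16N(\eta+O_k(1/T))$. This is less than $\rho N$ for large $T$, a contradiction.
\qed

\section{Proof of Theorems~\ref{T2} and~\ref{T3}}

\subsection{Proof of Theorem~\ref{T2}}

Let $\eps_0$ be small, let $A_0$ be given by Theorem~\ref{T1} for the order $k+1$
and this $\eps_0$, and take $A=2A_0+1$. Put $H_0=\lceil L^{A_0}\rceil$. We cover
$[1,H]$ by at most $2H/H_0$ intervals of length $H_0$. Translating $h$ merely
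replaces the $g_i$ by translates. So, at the cost of a factor $2$, we may assume
that $H=H_0$ and $N\ge H^2$.

For suitable $c(h)$ of modulus $1$, the sum to be estimated equals
$$
\frac1H\sum_{0\le x<N}S_x+O(H^2),\qquad
S_x=\sum_{h\le H}\ \sum_{x<n\le x+H}c(h)f_a(n)\prod_{i=1}^kg_i(n+t_ih).
$$
Let $\tau=\max|t_i|$ and choose a prime $M$ with $4\tau H<M\le8\tau H$. We restrict
$f_a$ to $(x,x+H]$, $c$ to $[1,H]$ and the $g_i$ to $(x-\tau H,x+H+\tau H]$, and
view them as functions on $\Z_M$. The $k+2$ forms $n$, $h$, $n+t_ih$ are pairwise
non-proportional modulo $M$. The generalized von Neumann inequality (that is,
$k+1$ applications of Cauchy--Schwarz; see~\cite[Section~11.1]{TV}) gives
$$
|S_x|\le M^2\|f_a1_{(x,x+H]}\|_{U^{k+1}(\Z_M)}\le M^2\|f_a\|_{U^{k+1}(x,x+H]}.
$$
By Theorem~\ref{T1}, our sum is $O(\tau^2\eps_0HN+H^2)$, which suffices. \qed

\subsection{Proof of Theorem~\ref{T3}}

Shifting $n$ by a bounded amount, we may assume that $c_0\ne0$. Put
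$G(z)=\sum c_iz^i$, so that $G(0)G(1)\ne0$. Let $d$ be a large common multiple of
the orders of those zeros of $G$ which are roots of unity. For such a zero $z$ we
have $G(z^d)=G(1)\ne0$. The powers of any other zero $z$ are distinct, so that
$G(z^d)\ne0$ once $d$ is large.

Thus $G(z^d)$ is a unit of the finite-dimensional algebra $\Q[z]/(G)$, and its
inverse is a polynomial in $G(z^d)$. Clearing denominators, we find integers
$C\ge1$, $u_j$, $v_j$ such that
$$
C=\sum_ju_jz^{dj}G(z^d)+\sum_jv_jz^jG(z).
$$
We apply the linear map $z^j\mapsto d/(dX+j)$ and obtain the identity
\begin{equation}\label{id}
\frac CX=\sum_ju_jF(X+j)+d\sum_jv_jF(dX+j).
\end{equation}

Put $\psi(n)=e_m(aF(n))$, with $\psi(n)=0$ at the poles, and suppose that
$|\sum_{n\le N}\psi(n)|>(1-\kappa)N$. Then for some $\zeta$ of modulus $1$ we have
$\sum_{n\le N}|\psi(n)-\zeta|^2\le2\kappa N$, and hence
$$
\sum_{n\le N}|\psi(n)-\zeta|\le\sqrt{2\kappa}\,N .
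$$
Let $N'=\lfloor N/2d\rfloor$ and $\ell=\sum u_j+d\sum v_j$. By \eqref{id}, for all
but $O(N/m+1)$ values of $n\le N'$,
$$
|f_{Ca}(n)-\zeta^\ell|\le\sum_j|u_j|\,|\psi(n+j)-\zeta|+d\sum_j|v_j|\,|\psi(dn+j)-\zeta| .
$$
Summing over $n$, we get
$$
\Bigl|\sum_{n\le N'}f_{Ca}(n)\Bigr|\ge N'-O_F\bigl(\sqrt\kappa\,N+N/m+1\bigr).
$$
For small $\kappa$ this exceeds $N'/2$, which contradicts \eqref{one}. \qed

\section{Proof of Theorem~\ref{T4}}

Let $A_0\ge4$ be given by Theorem~\ref{T1} for the order $2$ and a small
$\eps_0$, and take $A=2A_0+1$. Put $H_0=\lceil L^{A_0}\rceil$, so that
$(\log N)^4\le H_0\le N^{1/2}$. It suffices to estimate
$$
\Sigma=\sum_{h\le H_0}c(h)\sum_{p\le N}f_a(p+h_0+h),\qquad|c(h)|\le1,
$$
for each $0\le h_0<N$. Let $S_x$ be the part of $\Sigma$ with
$x<p+h_0+h\le x+H_0$. Then
$$
\Sigma=\frac1{H_0}\sum_{0\le x<3N}S_x+O(H_0^2).
$$
Let $E_x$ count the quadruples $p$, $p+u$, $p+v$, $p+u+v$ of primes up to $N$ lying
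in $(x-h_0-H_0,x-h_0+H_0]$. We write $S_x$ as the integral of a product of three
exponential sums and apply H\"older's inequality with exponents $4,2,4$. This gives
$$
|S_x|\le H_0^{3/4}\|f_a\|_{U^2(x,x+H_0]}\cdot H_0^{1/2}\cdot E_x^{1/4}.
$$

Put $\Delta=|uv(u^2-v^2)|$. If $\Delta\ne0$, the upper bound
sieve~\cite[Theorem~2.3]{HR} shows that the number of quadruples with given $u,v$ is
$$
\ll\Bigl(\frac\Delta{\varphi(\Delta)}\Bigr)^3\frac N{(\log N)^4}.
$$
The factor $(\Delta/\varphi(\Delta))^3$ has bounded mean over $|u|,|v|\le2H_0$, by
H\"older's inequality and the boundedness of the moments of $n/\varphi(n)$. The
pairs with $\Delta=0$ give $O(H_0N)$ quadruples. Each quadruple is counted for at
most $2H_0$ values of $x$. Hence
$$
\sum_xE_x\ll\frac{H_0^3N}{(\log N)^4}.
$$
By H\"older's inequality and Theorem~\ref{T1},
$$
\Sigma\ll H_0^{1/4}(\eps_0N)^{3/4}\Bigl(\frac{H_0^3N}{(\log N)^4}\Bigr)^{1/4}+H_0^2
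\ll\eps_0^{3/4}H_0\pi(N).
$$
Covering $[1,H]$ by at most $2H/H_0$ intervals of length $H_0$ completes the proof.
\qed

\end{document}
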